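\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\lsm}{\lesssim}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}

\title[Blow-up for the real defocusing wave equation]{Finite time blow-up for the real valued defocusing supercritical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The defocusing equation $\Box u+u^p=0$ for a real scalar field is a basic model of a Hamiltonian equation whose energy is positive but, for large $p$, too weak to control small scales. Using imploding relativistic flows, Shao, Wei and Zhang constructed smooth complex valued solutions that blow up. The real case was left open. A real solution has to oscillate where a complex one rotates, and the oscillation is exposed to parametric resonance. We avoid this instability by solving a final data problem across the flow lines rather than along them. We obtain real, smooth, compactly supported data that blow up in finite time, for $d\ge4$ with $p=7$ or odd $p\ge29$, and for $d\ge5$ with odd $p\ge17$.
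\end{abstract}

\maketitle

\section{Introduction}

We consider the defocusing nonlinear wave equation
\begin{align}\label{nlw}
\Box u+u^p=0,\qquad \Box=\partial_t^2-\Delta,\qquad x\in\R^d.
\end{align}
Here $u=u(t,x)$ is real valued and $p\ge3$ is an odd integer. Smooth compactly supported data give a unique smooth local solution, which conserves the energy
\begin{align*}
\int_{\R^d}\Bigl(\frac12u_t^2+\frac12|\nabla u|^2+\frac1{p+1}u^{p+1}\Bigr)dx.
\end{align*}
For $d\ge3$ the equation is called subcritical, critical or supercritical according as $p$ is less than, equal to or greater than $1+4/(d-2)$. The question addressed here is whether smooth solutions always stay smooth.

In the subcritical case global regularity goes back to J\"orgens \cite{J}. In the critical case it is due to Struwe \cite{St}, Grillakis \cite{Gr} and Shatah and Struwe \cite{SS}. The supercritical case is a long-standing problem; see \cite{Bo,Tao}. Kenig and Merle \cite{KM} and Killip and Visan \cite{KV} showed, in various ranges of $(d,p)$, that a radial solution can break down only if its critical Sobolev norm is unbounded.

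The examples of breakdown that we know of all have more than one real component. Tao \cite{Tao} constructed a defocusing system in three dimensions, with many components and a specially designed potential, that blows up. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} proved blow-up for supercritical defocusing Schr\"odinger equations by comparing them with an imploding compressible fluid. Shao, Wei and Zhang \cite{SWZ1,SWZ2} constructed imploding solutions of the relativistic Euler equations and deduced blow-up for the complex valued equation $\Box u+|u|^{p-1}u=0$ when $d=4$, $p\ge29$ or $d\ge5$, $p\ge17$. Buckmaster and Chen \cite{BC} added the case $d=4$, $p=7$. To our knowledge no smooth real solution of \eqref{nlw} was known to blow up, for any $d$ and $p$. We shall construct such solutions for all the pairs $(d,p)$ just listed.

The obstacle in the real case can be described as follows. The complex solutions behave like $Ae^{is}$, where the amplitude $A$ and the phase $s$ tend to infinity at the singular point. Once $e^{is}$ is factored out, the linearized equation has slowly varying coefficients, and energy estimates lose only a power of $s$. By the modulation theory of Whitham \cite{W} and Luke \cite{L}, the real counterpart of $Ae^{is}$ is $AF(s)$, where $F$ is a periodic solution of $F''+F^p=0$. The linearized equation now contains the Hill operator
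\begin{align}\label{hill}
H=-\partial_\theta^2-pF(\theta)^{p-1}.
\end{align}
For instance, a perturbation of the solution $F(t)$ with wave number $K$ satisfies $Hw=K^2w$, and it grows exponentially whenever $K^2$ lies in a spectral gap of $H$. This is the parametric resonance familiar from cosmological preheating \cite{GKLS}. One must therefore expect estimates in time, forward or backward, to lose a factor $e^{Cs}$. An approximate solution with error $O(s^{-N})$ cannot pay for this, however large $N$ is.

Our method comes from the work of Jang, Li and Zhang \cite{JLZ} on the two dimensional Euler--Poisson system. They prescribe the solution at $t=\infty$, subtract the explicit terms that decay slowly, and cut the equation off at large times to make it solvable. Bounds independent of the cutoff then follow from energy estimates alone, through an infinite time Gronwall lemma: if $B\ge0$, $B=O(t^{-M})$ and $M>C$, then
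\begin{align}\label{gronwall}
|B'|\le\frac CtB+\frac{\epsilon}{t^{1+M}}\qquad\Longrightarrow\qquad B\le\frac{\epsilon}{M-C}\,t^{-M}.
\end{align}
A non-integrable coefficient does no harm if the source decays fast enough.

We apply this scheme with a \emph{spacelike} variable in the role of time. Let $y$ label the flow lines of the imploding fluid, with $y=0$ on the axis $x=0$. The mass inside the backward light cone tends to zero at its tip, so $y\to0$ there, and $1/y$ can serve as the variable $t$ in \eqref{gronwall}. For radial functions the linearized equation is essentially
\begin{align*}
c\Bigl(\partial_y^2+\frac{d-1}y\partial_y\Bigr)w+Hw=g,\qquad c>0.
\end{align*}
Its coefficients do not oscillate in $y$, so the positive gaps of $H$ play no role in the evolution in $y$. The price is that $H$ has negative spectrum. It turns out to be a single band, separated from the rest by a gap, and on that band the equation is elliptic. The use of a space variable for the evolution is the idea of spatial dynamics, due to Kirchg\"assner \cite{K} and applied to wave equations in \cite{GS}. From \cite{SWZ2} we take the plan of expanding to infinite order around an imploding flow.

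The proof has five steps.

\texttt{Step 1}. Reformulation. In coordinates moving with the fluid, \eqref{nlw} becomes an equation that $F(s)$ solves up to $O(s^{-2})$.

\texttt{Step 2}. Removal of the slowly decaying terms. We correct the phase and the shape of the oscillation until the error decays faster than every power of $s$.

\texttt{Step 3}. Truncation. We adapt the coordinates to the corrected phase and cut off the equation for the remainder near the singular point.

\texttt{Step 4}. Uniform linear estimates. We solve outward from the axis on the nonnegative spectrum of $H$, using a weighted form of \eqref{gronwall}, and we solve an elliptic problem on the negative spectrum.

\texttt{Step 5}. Contraction and smoothness. We remove the cutoff and show that the limit is smooth up to the light cone.

\medskip\noindent
\textbf{Organization of the paper}. Section \ref{sec_ref} contains the reformulation and the statements of the results. The approximate solution is built in Section \ref{sec_app}. Section \ref{sec_red} sets up the truncated problem, and Section \ref{sec_lin} solves its linear part. The proof is completed in Section \ref{sec_con}.

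\section{Reformulation and main results}\label{sec_ref}

Let $d\ge4$ and let $p\ge3$ be odd. We put the singular point at the origin of space-time and write
\begin{align*}
k=d-1,\qquad \ell=1+\frac4{p-1},\qquad \tau=-t>0,\qquad r=|x|,\qquad Z=\frac r\tau .
\end{align*}
We say that $(d,p)$ \emph{admits a profile} if there are $\beta\in(1,d/\ell)$ and a smooth odd function $v:[-1,1]\to(-1,1)$ such that
\begin{align}\label{ode}
Z\bigl[(1-Zv)^2-\ell(Z-v)^2\bigr]v'=(1-v^2)\bigl[\beta\ell(1-v^2)Z-kv(1-Zv)\bigr].
\end{align}
This is the equation for self-similar radial flows of a relativistic fluid with sound speed $\ell^{-1/2}$. We quote the existence theorem on which the complex valued constructions rest. Nothing else from those papers is needed.

\begin{thm}[\cite{SWZ1,SWZ2}, and \cite{BC} for $p=7$]\label{thm_profile}
Let $p$ be odd. Suppose that $d=4$ and $p\ge29$, or $d=5$ and $p\ge17$, or $(d,p)=(4,7)$. Then for some $\beta\in(1,k/(\ell+\sqrt\ell))$ the equation \eqref{ode} has a smooth odd solution $v:\R\to(-1,1)$. In particular $(d,p)$ admits a profile.
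\end{thm}

Fix a profile. At $Z=1$ the coefficient of $v'$ is $(1-\ell)(1-v)^2\ne0$. Hence $v$ solves \eqref{ode} on some $[0,Z_*]$ with $Z_*>1$, and we may assume $|v|<1$ and $Zv<1$ there. For $Z\le Z_*$ define
\begin{align*}
s=\tau^{1-\beta}\Theta(Z),\qquad \Theta(Z)=\exp\Bigl((\beta-1)\int_0^Z\frac{v(Z')\,dZ'}{1-Z'v(Z')}\Bigr).
\end{align*}
Then $s_t=(\beta-1)\tau^{-\beta}\Theta/(1-Zv)>0$ and $s_r=vs_t$. Set
\begin{align*}
\omega=(s_t^2-s_r^2)^{1/2},\qquad A=\omega^{2/(p-1)},\qquad\text{so that } A^2=\omega^{\ell-1}.
\end{align*}
We have $A^2s_t=\tau^{-\beta\ell}J(Z)$, where
\begin{align*}
\frac{J'}J=\ell\,\frac{\beta v+Zv'}{1-Zv}-(\ell-1)\frac{vv'}{1-v^2}.
\end{align*}
Dividing \eqref{ode} by $Z(1-v^2)(1-Zv)$ gives $\beta\ell+(Z-v)J'/J-v'-kv/Z=0$. This is the conservation law $\partial_t(r^kA^2s_t)=\partial_r(r^kA^2s_r)$. Therefore the mass coordinate $\xi=(d\int_0^rA^2s_t\,r^kdr)^{1/d}$ satisfies
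\begin{align}\label{dxi}
\xi^k\,d\xi=r^kA^2(s_t\,dr+s_r\,dt),\qquad \xi^k\,ds\wedge d\xi=A^{p+1}r^k\,dt\wedge dr.
\end{align}
The function $\xi$ is homogeneous of degree $1-\beta\ell/d>0$ in $(\tau,r)$. Put
\begin{align*}
\gamma=\frac{1-\beta\ell/d}{\beta-1}>0,\qquad \zeta=\xi s^\gamma .
\end{align*}
Then $\zeta$ is a smooth odd function of $Z$ alone. We have $\zeta'(0)>0$, and $\zeta'\ne0$ elsewhere by \eqref{dxi}. Write $\zeta_1=\zeta(1)$ and $\zeta_*=\zeta(Z_*)$. In the coordinates $(s,\xi)$ the backward light cone is $\{\zeta\le\zeta_1\}$, and its tip corresponds to $s=\infty$.

By \eqref{dxi}, $ds$ and $d\xi$ are orthogonal for the Minkowski metric, and $\xi_r^2-\xi_t^2=\omega^2c_0$ with $c_0=(r/\xi)^{2k}A^4$. We substitute $u=A\psi$ and write the identity $A\Box(A\psi)=\partial^\alpha(A^2\partial_\alpha\psi)+\psi A\Box A$ in these coordinates. For radial $\psi$ the result is
\begin{align}\label{normal}
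\Box u+u^p=A^p\cN(\psi),\qquad \cN(\psi)=\psi_{ss}-\cA\psi+q\psi+\psi^p,
\end{align}
where $\cA\psi=\xi^{-k}\partial_\xi(\xi^kc_0\psi_\xi)$ and $q=A^{-p}\Box A$. By homogeneity,
\begin{align*}
c_0=s^{-2-2\gamma}\hat c(\zeta),\qquad q=s^{-2}\hat q(\zeta),
\end{align*}
with $\hat c>0$ and $\hat q$ smooth and even.

Let $F$ be the solution of
\begin{align*}
F''+F^p=0,\qquad F(0)=1,\quad F'(0)=0,
\end{align*}
and let $2L$ be its minimal period. It is \emph{antiperiodic}, by which we always mean $F(\theta+L)=-F(\theta)$. By \eqref{normal}, $\cN(F(s))=qF(s)=O(s^{-2})$. Our main result says that this approximate solution is shadowed by a true one.

\begin{thm}\label{thm_main}
Suppose that $(d,p)$ admits a profile. Then there are $T>0$ and real radial functions $u_0,u_1\in C_c^\infty(\R^d)$ such that the solution of \eqref{nlw} with $(u,u_t)=(u_0,u_1)$ at $t=-T$ is smooth on $[-T,0)\times\R^d$ and satisfies
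\begin{align*}
u=A\bigl(F(s)+o(1)\bigr)\qquad\text{as }t\uparrow0,\text{ uniformly for }|x|\le|t|.
\end{align*}
In particular $u$ blows up at $t=0$, and
\begin{align*}
u(t,0)=\bigl((\beta-1)|t|^{-\beta}\bigr)^{\frac2{p-1}}\Bigl(F\bigl(|t|^{1-\beta}\bigr)+o(1)\Bigr).
\end{align*}
\end{thm}

\begin{cor}\label{cor_main}
Let $p$ be odd. Suppose that $d\ge4$ and $p=7$, or $d\ge4$ and $p\ge29$, or $d\ge5$ and $p\ge17$. Then there are real initial data in $C_c^\infty(\R^d)$ for which \eqref{nlw} has no global smooth solution.
\end{cor}

\begin{rem}
The function $u(t,0)$ changes sign infinitely often and is unbounded above and below. Since $\beta>1$, its envelope grows faster than the scale invariant rate $|t|^{-2/(p-1)}$.
\end{rem}

\begin{rem}
We make no claim of stability, and parametric resonance suggests that these solutions are very unstable. We also make no claim about $d=3$. The proof in \cite{BC} is computer assisted, and it is used only for $p=7$.
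\end{rem}

\section{Construction of the approximate solution}\label{sec_app}

A smooth function of $(t,x)$, defined for small $\tau$ in a cone, is called \emph{tempered} if each of its derivatives (including the function itself) is $O(\tau^{-C})$ for some $C$. It is called \emph{flat} if each derivative is $O(\tau^N)$ for every $N$. The derivative $\partial_s$ is taken at fixed $\xi$. The goal of this section is the next theorem.

\begin{thm}\label{thm_app}
For large $s$ and $|\zeta|\le\zeta_*$ there are smooth real functions $\phi$ and $\psi^a$, even in $\zeta$, such that
\begin{gather}
|(s\partial_s)^i\partial_\zeta^j\phi|\le C_{ij}s^{-1/2}\qquad(i,j\ge0),\label{phi}\\
\psi^a=\Bigl(1+\frac2{p-1}\phi_s\Bigr)F(s+\phi)+O(s^{-2}).\label{psia}
\end{gather}
Moreover $u^a=A\psi^a$ is tempered and $\Box u^a+(u^a)^p$ is flat.
\end{thm}

For an integer $j$ let $\cS^j$ be the space of finite sums of terms $s^i(\log s)^lg(\zeta,\theta)$. Here $i\le j$ and $l\ge0$ are integers, and $g$ is smooth, even in $\zeta\in[-\zeta_*,\zeta_*]$ and $2L$-periodic in an independent variable $\theta$. An element that does not depend on $\theta$ is called \emph{slow}. We have
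\begin{align}\label{count}
\partial_s\cS^j\subset\cS^{j-1},\qquad \cA\cS^j\subset\cS^{j-2},\qquad c_0\,\partial_\xi\cS^i\,\partial_\xi\cS^j\subset\cS^{i+j-2}.
\end{align}
Theorem \ref{thm_app} rests on two facts. The first concerns the acoustic operator of the flow. A statement of the same kind is proved in \cite{SWZ2}.

\begin{prop}\label{prop_ac}
For every slow $a\in\cS^j$ there is a slow $\chi\in\cS^{j+2}$ with $(\ell\partial_s^2-\cA)\chi=a$.
\end{prop}

We prove this at the end of the section. The second fact concerns the Hill operator \eqref{hill}.

\begin{lem}\label{lem_hill}
On antiperiodic functions the kernel of $H$ is spanned by $F'$. On $L^2(\R)$ the spectrum of $H$ does not meet $(-\kappa,0)$, for some $\kappa>0$.
\end{lem}

\begin{proof}
The potential has period $L$. We use the oscillation theory of Hill's equation \cite[Chapters 2, 3 and 5]{E}. An antiperiodic eigenfunction with exactly one zero in $[0,L)$ belongs to one of the two lowest antiperiodic eigenvalues. The open interval between these two contains no spectrum of $H$ on $L^2(\R)$.

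Now $HF'=0$, and $F'$ has exactly one zero in $[0,L)$. On the other hand
\begin{align}\label{HF}
HF=-(p-1)F^p,
\end{align}
so $\int_0^LF\,HF<0$ and the lowest antiperiodic eigenvalue is some $-\kappa<0$. Hence $0$ is the second one, and it is simple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_app}]
Let $\phi\in\cS^{-1}$ be slow, let $G\in\cS^{-2}$ be antiperiodic in $\theta$, and put $U=F(\theta)+G$. Then $\cN(U|_{\theta=s+\phi})=E|_{\theta=s+\phi}$, where
\begin{align*}
E={}&\bigl[(1+\phi_s)^2-c_0\phi_\xi^2\bigr]U_{\theta\theta}+U^p+(\phi_{ss}-\cA\phi)U_\theta\\
&+2(1+\phi_s)U_{s\theta}-2c_0\phi_\xi U_{\xi\theta}+(\partial_s^2-\cA+q)U.
\end{align*}
Since $p$ is odd, $E$ is antiperiodic. We start from $\phi=G=0$, for which $E=qF\in\cS^{-2}$.

Suppose that $E\in\cS^{-j}$ with $j\ge2$. Write $E=aF'+E^\perp$, with $a$ slow and $E^\perp$ orthogonal to $F'$ in $L^2(0,L)$. By Proposition \ref{prop_ac} and Lemma \ref{lem_hill} there are a slow $\phi_j\in\cS^{2-j}$ and an antiperiodic $G_j\in\cS^{-j}$ with
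\begin{align*}
(\ell\partial_s^2-\cA)\phi_j=-a,\qquad HG_j=E^\perp .
\end{align*}
For $j=2$ we have $a=0$. We then take $\phi_2=0$ and $G_2=qH^{-1}F$, which contains no logarithm. Make the replacement
\begin{align*}
\phi\to\phi+\phi_j,\qquad G\to G+\frac2{p-1}(\partial_s\phi_j)F+G_j .
\end{align*}
It preserves the conditions $\phi\in\cS^{-1}$ and $G\in\cS^{-2}$. By \eqref{count}, the resulting change of $E$ modulo $\cS^{-j-1}$ is
\begin{align*}
(\partial_s\phi_j)\Bigl(2F''-\frac2{p-1}HF\Bigr)-HG_j+\Bigl(\partial_s^2\phi_j-\cA\phi_j+\frac4{p-1}\partial_s^2\phi_j\Bigr)F'.
\end{align*}
The first term vanishes by \eqref{HF}, and the others add up to $-E$. So the new error lies in $\cS^{-j-1}$.

Sum the corrections by Borel's procedure, cutting off the $j$-th one to sufficiently large $s$, and set $\psi^a=U|_{\theta=s+\phi}$. The final $E$ is $O(s^{-N})$ with all its derivatives, for every $N$. Absorbing the logarithms in the terms with $j\ge3$ into $s^{1/2}$ gives \eqref{phi} and \eqref{psia}. The last assertion holds because $s$, $\zeta^2$ and $A$ are smooth homogeneous functions of $(t,x)$, and $s\sim\tau^{1-\beta}$ with $\beta>1$.
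\end{proof}

It remains to prove Proposition \ref{prop_ac}. We need two elementary lemmas.

\begin{lem}\label{lem_sonic}
The function $\alpha=\hat c-\ell\gamma^2\zeta^2$ has exactly one zero $\zeta_0$ in $[0,\zeta_*]$. This zero is simple and $0<\zeta_0<\zeta_1$.
\end{lem}

\begin{proof}
Put $m=(Z-v)/(1-Zv)$. Euler's identity for the homogeneous functions $s$ and $\xi$ reads
\begin{align*}
(\beta-1)s=\tau s_t(1-Zv),\qquad \gamma(\beta-1)\xi=\sqrt{c_0}\,\tau s_t(Z-v).
\end{align*}
Hence $m=\gamma\zeta/\sqrt{\hat c}\ge0$ and $\alpha=\hat c\,(1-\ell m^2)$. Since $m=0$ at $Z=0$ and $m=1$ at $Z=1$, there is a zero in between. We have $Z=(m+v)/(1+mv)$, and \eqref{ode} can be written as
\begin{align}\label{ode2}
Z(1-Zv)(1-\ell m^2)v'=(1-v^2)\bigl[\beta\ell m-(k-\beta\ell)v\bigr].
\end{align}
At any zero of $\alpha$ we get $m=\ell^{-1/2}$ and $(k-\beta\ell)v=\beta\sqrt\ell$. Thus $k\ne\beta\ell$, and $v$ and $Z$ are determined. If $m'$ vanished there, differentiating \eqref{ode2} would give $v'=0$. This contradicts $Z=(m+v)/(1+mv)$.
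\end{proof}

\begin{lem}\label{lem_frob}
On an interval containing $x=0$ consider
\begin{align*}
xg''+b_\nu(x)g'+e_\nu(x)g=a(x),
\end{align*}
where $a,b_\nu,e_\nu$ are smooth in $x$ and $b_\nu,e_\nu$ are polynomials in $\nu\in\mathbb C$. Assume that $b_\nu(0)$ is either a positive constant or nonconstant. If $b_\nu(0)\notin\{0,-1,-2,\dots\}$, there is a unique smooth solution with a given value $g(0)$. It is a meromorphic function of $\nu$ with values in $C^\infty$.
\end{lem}

\begin{proof}
The Taylor coefficients of $g$ are found recursively by dividing by $(j+1)(j+b_\nu(0))$, so they are rational in $\nu$. Let $\nu$ range over a bounded set and take $N$ so large that $N+\operatorname{Re}b_\nu(0)\ge1$. After we subtract the Taylor polynomial of degree $N$, the right side becomes $x^N\tilde a$ with $\tilde a$ smooth. Writing the derivative of the remainder as $x^Nh$, we get
\begin{align*}
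xh'+(N+b_\nu(0))h=\tilde a-(b_\nu(x)-b_\nu(0))h-xe_\nu\int_0^1\varsigma^Nh(\varsigma x)\,d\varsigma .
\end{align*}
The left side is inverted by $h\mapsto\int_0^1\varsigma^{N+b_\nu(0)-1}h(\varsigma x)\,d\varsigma$. The terms containing $h$ on the right have a factor $x$. So for each $j$ and small $\epsilon$ we have a contraction in $C^j(|x|\le\epsilon)$ with the norm $\sum_{i\le j}\epsilon^i\sup|h^{(i)}|$, whose linear part is holomorphic in $\nu$. Away from $x=0$ the equation is regular. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_ac}]
We have $(\ell\partial_s^2-\cA)(s^\nu g(\zeta))=s^{\nu-2}P_\nu g$, where
\begin{align*}
P_\nu g=-\alpha g''+\Bigl(\ell\gamma(2\nu-1+\gamma)\zeta-\hat c\,'-\frac{k\hat c}\zeta\Bigr)g'+\ell\nu(\nu-1)g .
\end{align*}
Let $\hat a(\zeta)$ be smooth and even. Lemma \ref{lem_frob} applies to $P_\nu g=\hat a$ on $[0,\zeta_0)$ in the variable $x=\zeta^2$, with $b_\nu(0)=d/2$. By Lemma \ref{lem_sonic} it also applies on $(0,\zeta_*]$ in the variable $x=\zeta-\zeta_0$, with $b_\nu(0)$ nonconstant. On each interval we obtain a smooth particular solution and a nonzero smooth homogeneous solution, all meromorphic in $\nu$.

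We claim that the two homogeneous solutions are independent on $(0,\zeta_0)$ when $\nu$ is large, real and not a pole. Otherwise $P_\nu g=0$ has a real smooth even solution on $[-\zeta_0,\zeta_0]$ with a positive maximum. If the maximum is attained in $[0,\zeta_0)$, the terms of $P_\nu g$ containing derivatives are nonnegative there. The same is true if it is attained at $\zeta_0$, where $\alpha=0$, $g'\ge0$, and the coefficient of $g'$ is positive. Since $\ell\nu(\nu-1)g>0$, this is a contradiction.

Thus the Wronskian does not vanish identically in $\nu$. Matching the two particular solutions gives a meromorphic family $g_\nu$ of smooth even solutions of $P_\nu g_\nu=\hat a$ on $[-\zeta_*,\zeta_*]$. The function
\begin{align*}
\chi=l!\operatorname*{Res}_{\nu=i+2}\frac{s^\nu g_\nu(\zeta)}{(\nu-i-2)^{l+1}}\in\cS^{i+2}
\end{align*}
satisfies $(\ell\partial_s^2-\cA)\chi=s^i(\log s)^l\hat a$. We conclude by linearity, taking real parts.
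\end{proof}

\section{Reduction of the problem and the truncated system}\label{sec_red}

The potential $p(\psi^a)^{p-1}$ is nearly periodic in $s+\phi$ rather than in $s$. We therefore take $\theta=s+\phi$ as a coordinate and complete it to an orthogonal system.

\begin{lem}\label{lem_coord}
Fix $\zeta_1<\zeta_2<\zeta_3<\zeta_*$. For large $s$ there are smooth coordinates $(\theta,y)$, with $\theta=s+\phi$ and with $y=0$ on the axis, that have the following properties. For large $\theta$ they cover the region $0\le y\theta^\gamma\le\zeta_3$, and the cone $\zeta\le\zeta_1$ lies in $y\theta^\gamma<\zeta_2$. The equation $\cN(\psi^a+w)=0$ is equivalent to
\begin{align}\label{rem}
c\Delta_yw+Hw=a_0w+a_1w_\theta+a_2w_y+N(w)+e,\qquad \Delta_y=\partial_y^2+\frac ky\partial_y .
\end{align}
Here $N(w)$ is a combination of $w^2,\dots,w^p$ with bounded coefficients, $e=O(\theta^{-j})$ for every $j$, and
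\begin{gather}
c\sim\theta^{-2-2\gamma},\qquad |\partial_\theta\log c|\lsm\theta^{-1},\qquad|\partial_y\log c|\lsm\theta^\gamma,\label{cb}\\
|a_0|+|a_1|\lsm\theta^{-2},\qquad |a_2|\lsm\theta^{-1}\sqrt c.\label{ab}
\end{gather}
\end{lem}

\begin{proof}
Let $V=-c_0\phi_\xi/(1+\phi_s)$. It is odd in $\xi$, and \eqref{phi} gives
\begin{align*}
|(s\partial_s)^i\partial_\xi^jV|\lsm s^{-5/2+(j-1)\gamma},\qquad |V|\lsm s^{-5/2}\xi .
\end{align*}
For a large fixed $s_1$ define $y$ by $y_s+Vy_\xi=0$ and $y(s_1,\xi)=\xi$. Along a characteristic, $d\log\zeta/ds=\gamma/s+O(s^{-5/2})>0$. So backward characteristics stay in $\zeta\le\zeta_*$, and $y$ is well defined for $s\ge s_1$.

We have $y_\xi=\exp(-\int_{s_1}^sV_\xi)$, where the integral is taken along the characteristic. Thus $y_\xi$ and $y/\xi$ are as close to $1$ as we wish if $s_1$ is large. Differentiating this formula and the transport equation, we find
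\begin{align}\label{yb}
|y_{\xi\xi}|\lsm s^\gamma,\qquad|y_s|\lsm s^{-5/2}\xi,\qquad|y_{s\xi}|\lsm s^{-5/2},\qquad |y_{ss}|\lsm s^{-7/2-\gamma}.
\end{align}
Also $d\theta/ds$ is close to $1$ along the characteristics. Hence $(\theta,y)$ are coordinates. Since $y\theta^\gamma/\zeta$ is close to $1$, the assertions about the two regions hold.

By construction $\theta_sy_s-c_0\theta_\xi y_\xi=0$. Put $\Omega^2=\theta_s^2-c_0\theta_\xi^2$ and $c=\Omega^{-2}(c_0y_\xi^2-y_s^2)$. Then
\begin{align*}
\Omega^{-2}(\partial_s^2-\cA)=\partial_\theta^2-c\Delta_y+a_1\partial_\theta+a_2\partial_y,
\end{align*}
where $\Omega^2a_1=\phi_{ss}-\cA\phi$ and
\begin{align*}
\Omega^2a_2=y_{ss}-\partial_\xi(c_0y_\xi)-kc_0y_\xi\frac{y-\xi y_\xi}{\xi y}-\frac{ky_s^2}y .
\end{align*}
The bounds for $c$, $a_1$ and $a_2$ follow from \eqref{phi}, \eqref{yb} and $|y-\xi y_\xi|\lsm s^\gamma\xi^2$. Finally $\Omega^2=1+2\phi_s+O(s^{-3})$, while \eqref{psia} gives $(\psi^a)^{p-1}=(1+2\phi_s)F(\theta)^{p-1}+O(s^{-2})$. Therefore
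\begin{align*}
a_0=\Omega^{-2}\bigl(q+p(\psi^a)^{p-1}\bigr)-pF(\theta)^{p-1}=O(s^{-2}).
\end{align*}
This proves \eqref{rem}, with $e=\Omega^{-2}\cN(\psi^a)$.
\end{proof}

We now introduce three parameters: a small $\delta>0$, a number $R$ that is large depending on $\delta$, and an integer $n>4R$. \emph{From here on, the constants implicit in $\lsm$ and $\sim$ do not depend on $\delta$, $R$ or $n$.}

Let
\begin{align*}
D_n=\{4R\le\theta\le n,\ 0\le y\theta^\gamma\le\zeta_2\}\subset\R\times[0,1].
\end{align*}
Choose a smooth function $\sigma(\theta)\ge R$ on $\R$ which equals $\theta$ on $[2R,2n]$, is constant near $\pm\infty$, and satisfies $|\sigma'|+|\sigma''|\lsm1$. Choose a smooth cutoff $0\le\chi_n\le1$ which equals $1$ on $D_n$, is supported in $\{2R\le\theta\le2n,\ y\theta^\gamma\le\zeta_3\}$, and satisfies $|\partial_\theta\chi_n|\lsm\theta^{-1}$ and $|\partial_y\chi_n|\lsm\theta^\gamma$. Replace $c$ by
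\begin{align*}
\chi_nc+(1-\chi_n)\sigma^{-2}(y+\sigma^{-\gamma})^2,
\end{align*}
and keep the name $c$. By \eqref{cb}, on the whole strip $\R\times[0,1]$ we have
\begin{align}\label{cb2}
c\sim\sigma^{-2}(y+\sigma^{-\gamma})^2,\qquad|\partial_\theta\log c|\lsm\frac1\sigma,\qquad|\partial_y\log c|\lsm\frac1{y+\sigma^{-\gamma}} .
\end{align}
The truncated system is
\begin{align}\label{trunc}
c\Delta_yw+Hw=\mathbf 1_{D_n}\bigl(a_0w+a_1w_\theta+a_2w_y+N(w)+e\bigr)\qquad\text{on }\R\times(0,1).
\end{align}

We shall solve it with a weight that behaves like $y^{-M}$. The exponent $M$ increases slowly to infinity, and the weight levels off very near the axis. To define it, fix a smooth $\Psi$, depending only on $e$ and $\gamma$, with $\Psi=0$ on $(-\infty,0]$, $0\le\Psi''\le1$, $\Psi'\to\infty$, and
\begin{align}\label{Psi}
e\cdot\exp\Psi\bigl((\gamma+1)\log\theta\bigr)=O(\theta^{-j})\qquad\text{for every }j.
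\end{align}
Such a function exists. Indeed, take $\theta_j\uparrow\infty$ with $|e|\le\theta^{-2(\gamma+1)(j+1)}$ for $\theta\ge\theta_j$, and let $\Psi'$ exceed $j$ only to the right of $(\gamma+1)\log\theta_j$.

Fix also a smooth $\eta$ on $[0,\infty)$ with $\eta(0)>0$, $\frac12\le\eta'\le1$, and $\eta(x)=x$ for $x\ge1$. Set
\begin{gather*}
y_*=\sigma^{-\gamma-1/2},\qquad y^\sharp=y_*\eta(y/y_*),\qquad \rho=(y^\sharp)^{-1/\delta}\exp\Psi(-\log y^\sharp),\\
\lambda=-\partial_y\log\rho,\qquad\mu=\sqrt c\,\lambda,\qquad f=\sqrt\lambda\,\rho .
\end{gather*}
For fixed $n$ these functions are smooth on the strip, and are bounded above and below by positive constants.

\begin{lem}\label{lem_weight}
We have $\lambda\gtrsim1$ and
\begin{gather}
\sigma^{-1}\lsm\delta\mu,\qquad\mu\lsm\delta,\label{w1}\\
|\partial_\theta\log c|+|\partial_\theta\log\lambda|\lsm\delta\mu,\qquad|\partial_\theta\log\rho|+|\partial_\theta^2\log\rho|\lsm\delta\mu^2,\label{w2}\\
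|\partial_y\log c|+|\partial_y\log\lambda|\lsm\delta\lambda.\label{w3}
\end{gather}
\end{lem}

\begin{proof}
Let $M=\delta^{-1}+\Psi'(-\log y^\sharp)$. For large $R$ we have $\sigma^{-\gamma-1}\le y^\sharp\le1$, so $\delta^{-1}\le M\le\delta^{-1}+(\gamma+1)\log\sigma$. Moreover
\begin{align*}
\lambda=\frac{M\eta'(y/y_*)}{y^\sharp}\sim\frac M{y+y_*},\qquad\mu\sim\frac M\sigma\cdot\frac{y+\sigma^{-\gamma}}{y+y_*}.
\end{align*}
Thus $M/\sigma\lsm\mu\lsm M\sigma^{-1/2}$, which gives \eqref{w1} for large $R$. Next, $|\partial_\theta\log\lambda|\lsm1/\sigma$ and $|\partial_y\log\lambda|\lsm1/(y+y_*)$. Together with \eqref{cb2} this gives \eqref{w3} and the first part of \eqref{w2}.

For $y\ge y_*$ the weight $\rho$ does not depend on $\theta$. For $y\le y_*$ the first two $\theta$-derivatives of $\log\rho$ are $O(M/\sigma)$, and there $\mu^2\sim M^2/\sigma$. This gives the second part of \eqref{w2}.
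\end{proof}

\section{Solvability and uniform energy estimates for the linear system}\label{sec_lin}

We write $\|\cdot\|$ for the norm of $L^2(\R\times(0,1),d\theta\,dy)$. We write $|\cdot|_2$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\R,d\theta)$ at fixed $y$. Let $Y$ be $L^2$ of the strip, and let $X$ be the space of $w\in C([0,1];H^1(\R))$ with $w_y\in L^2$. Their norms are
\begin{align*}
\|g\|_Y&=\|f\mu^{-1}g\|,\\
\|w\|_X&=\|f\sqrt c\,w_y\|+\|f\mu w\|+\|f\mu w_\theta\|+\sup_y\bigl(|\rho\mu w|_2+|\rho\mu w_\theta|_2\bigr).
\end{align*}

\begin{prop}\label{prop_lin}
If $\delta$ is small, there is a linear operator $\cR:Y\to X$ such that $w=\cR g$ solves $c\Delta_yw+Hw=g$ on $\R\times(0,1)$ and
\begin{align}\label{lin}
\|w\|_X\lsm\|g\|_Y,\qquad\sup_\theta\bigl|(\rho\mu\,\partial_\theta^jw)(\theta,0)\bigr|\le C_j\|g\|_Y\quad(j\ge0).
\end{align}
The constants $C_j$ do not depend on $n$.
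\end{prop}

We begin with some properties of $H$. Let $\Pi$ be its spectral projection for $(-\infty,0)$ on $L^2(\R)$, and set
\begin{align*}
\Lambda=-H\Pi,\qquad H_+=H+\Lambda,\qquad B=1-\Pi+\Lambda,\qquad Q(w)=\langle H_+w,w\rangle .
\end{align*}
Then $H_+=H(1-\Pi)\ge0$. The operator $B$ is bounded, and $B\ge\kappa_0:=\min(1,\kappa)$ by Lemma \ref{lem_hill}.

By the same lemma, $H^j\Pi$ is the integral of $(2\pi i)^{-1}z^j(z-H)^{-1}$ over a compact contour in the resolvent set. By Floquet theory the Green function decays exponentially, uniformly on that contour. So the kernel of every $H^j\Pi$ decays exponentially off the diagonal. By local elliptic regularity, the kernels of $\Pi$ and $\Lambda$ are smooth and each of their derivatives is $O(\exp(-\kappa_1|\theta-\theta'|))$, for some $\kappa_1>0$.

Call a positive function $h$ \emph{moderate} if $|\partial_\theta\log h|\lsm\delta$. By Lemma \ref{lem_weight}, every fixed product of powers of $c,\lambda,\rho$ is moderate. Since $h(\theta)/h(\theta')\le\exp(C\delta|\theta-\theta'|)$, Schur's test shows that $\partial_\theta^j\Pi$ and $\Lambda$ are uniformly bounded on $L^2(h^2d\theta)$ when $\delta$ is small. If moreover $|\partial_\theta\log h|\lsm\delta\mu^i$ with $i=1$ or $2$, then
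\begin{align}\label{ratio}
\Bigl|\frac{h(\theta)}{h(\theta')}-1\Bigr|\lsm\delta\mu(\theta)^i\,|\theta-\theta'|\exp(C\delta|\theta-\theta'|).
\end{align}
For such $h$ we deduce
\begin{align}\label{ims}
\langle H_+w,h^2w\rangle=Q(hw)+O\bigl(\delta^2|h\mu w|_2^2\bigr),
\end{align}
because the difference of the two quadratic forms equals
\begin{align*}
-|h_\theta w|_2^2+\frac12\iint\Lambda(\theta,\theta')\bigl(h(\theta)-h(\theta')\bigr)^2w(\theta)w(\theta')\,d\theta\,d\theta'.
\end{align*}
We shall also use
\begin{align}\label{h1}
|h\mu w_\theta|_2\lsm Q(hw)^{1/2}+|h\mu w|_2 .
\end{align}
It suffices to prove this for $h=1$ and apply it to $hw$. For $h=1$ it follows from the two inequalities
\begin{align*}
\langle H_+w,\mu^2w\rangle&\ge|\mu w_\theta|_2^2-C|\mu w|_2\bigl(|\mu w_\theta|_2+|\mu w|_2\bigr),\\
\langle H_+w,\mu^2w\rangle&\le Q(w)^{1/2}Q(\mu^2w)^{1/2}\lsm Q(w)^{1/2}\bigl(|\mu w_\theta|_2+|\mu w|_2\bigr).
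\end{align*}

The next lemma is our version of \eqref{gronwall}.

\begin{lem}[Hyperbolic part]\label{lem_hyp}
There is a linear operator $\cR_1:Y\to X$ such that $w=\cR_1g$ solves $c\Delta_yw+H_+w=g$, vanishes at $y=0$, and satisfies
\begin{align*}
\|w\|_X+\|fH_+w\|_{L^2_yH^{-1}_\theta}\lsm\|g\|_Y.
\end{align*}
\end{lem}

\begin{proof}
By density we may assume $g\in C_c^\infty(\R\times(0,1))$. For $y$ bounded away from $0$ the equation is a wave equation with time $y$ and smooth bounded coefficients, perturbed by the smoothing operator $\Lambda$. Let $w$ be the solution that vanishes for small $y$. It is smooth in $y$ with values in every $H^j(\R)$.

Pairing the equation with $\rho^2w_y$ gives
\begin{align}\label{energy}
&\frac12\frac d{dy}\Bigl(|\rho\sqrt c\,w_y|_2^2+\langle H_+w,\rho^2w\rangle\Bigr)+\int\Bigl(\lambda+\frac ky-\frac{c_y}{2c}\Bigr)\rho^2cw_y^2\,d\theta+\langle H_+w,f^2w\rangle\notag\\
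&\qquad=\langle f\mu^{-1}g,f\sqrt c\,w_y\rangle+\frac12\langle[H_+,\rho^2]w,w_y\rangle .
\end{align}
By \eqref{w3} the integral on the left is at least $\frac12|f\sqrt c\,w_y|_2^2$. Put
\begin{align*}
I(y)=|f\sqrt c\,w_y|_2^2+Q(fw)+|f\mu w|_2^2 .
\end{align*}
To bound the commutator we use the second part of \eqref{w2}, \eqref{ratio} with $i=2$, the identity $\rho^2\mu^2=(f\mu)(f\sqrt c)$, and \eqref{h1}. They give
\begin{align*}
|\langle[H_+,\rho^2]w,w_y\rangle|\lsm\delta\bigl(|f\mu w|_2+|f\mu w_\theta|_2\bigr)|f\sqrt c\,w_y|_2\lsm\delta I .
\end{align*}
Now integrate \eqref{energy} from $0$ to $y$ and apply \eqref{ims} with $h=\rho$ and $h=f$. We obtain
\begin{align}\label{energy2}
&|\rho\sqrt c\,w_y|_2^2+Q(\rho w)+\int_0^y\bigl(|f\sqrt c\,w_y|_2^2+Q(fw)\bigr)\notag\\
&\qquad\lsm\delta|\rho\mu w|_2^2+\delta\int_0^yI+\|g\|_Y\Bigl(\int_0^yI\Bigr)^{1/2}.
\end{align}
The form $Q$ does not control $w$ itself. For this we note that, by \eqref{w3},
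\begin{align}\label{hardy}
\partial_y(\rho^2\mu^2w^2)=-(2+O(\delta))f^2\mu^2w^2+2(f\mu w)(f\sqrt c\,w_y).
\end{align}
Hence
\begin{align*}
|\rho\mu w|_2^2+\frac12\int_0^y|f\mu w|_2^2\le\int_0^y|f\sqrt c\,w_y|_2^2 .
\end{align*}
For small $\delta$ we can therefore absorb the first two terms on the right of \eqref{energy2}. This gives
\begin{align*}
\sup_y\bigl(Q(\rho w)+|\rho\mu w|_2^2\bigr)+\int_0^1I\lsm\|g\|_Y^2,
\end{align*}
and \eqref{h1} yields the bound in $X$.

Finally,
\begin{align*}
fH_+w=H_+(fw)+\partial_\theta(f_\theta w)+f_\theta w_\theta+[f,\Lambda]w .
\end{align*}
The $H^{-1}$ norm of the first term is $\lsm Q(fw)^{1/2}$, by the Cauchy--Schwarz inequality for $Q$. By \eqref{w2} and \eqref{ratio}, that of the other terms is $\lsm|f\mu w|_2+|f\mu w_\theta|_2$.
\end{proof}

\begin{lem}[Elliptic part]\label{lem_ell}
For $g\in Y$ there is a unique $w=\cR_2g\in L^2(\R;H^2(0,1))$ with $w_y=0$ at $y=0,1$ and $c\Delta_yw-Bw=g$. It satisfies
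\begin{align*}
\|w\|_Y+\|\sqrt c\,w_y\|_Y\lsm\|g\|_Y .
\end{align*}
\end{lem}

\begin{proof}
For $0\le\varsigma\le1$ consider, with the same boundary conditions,
\begin{align}\label{homotopy}
c\Bigl(w_{yy}+\frac{\varsigma k}yw_y\Bigr)-B_\varsigma w=g,\qquad B_\varsigma=1-\varsigma+\varsigma B\ge\kappa_0 .
\end{align}
By Hardy's inequality the left side defines a bounded operator into $L^2$, continuous in $\varsigma$. For $\varsigma=0$ it is invertible, being a family of coercive Neumann problems in $y$. By the method of continuity, it suffices to prove an a priori estimate that is uniform in $\varsigma$.

Let $h=f/\mu$, and put $m_0=\|hw\|$, $m_1=\|h\sqrt c\,w_y\|$ and $m_2=\|hcw_{yy}\|$. By \eqref{w1} and \eqref{w3},
\begin{align*}
\sqrt c\,\bigl(|\partial_y\log h|+|\partial_y\log c|\bigr)\lsm\mu\lsm\delta .
\end{align*}
Hardy's inequality applied to $hcw_y$ gives $\|hcw_y/y\|\lsm m_2+\delta m_1$. By \eqref{ratio}, conjugating $B_\varsigma$ by $h$ or by $h\sqrt c$ changes it by $O(\delta)$ in operator norm. So pairing \eqref{homotopy} with $h^2w$ gives
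\begin{align}\label{m0}
m_0\lsm\|g\|_Y+m_2+\delta m_1 .
\end{align}
Next pair \eqref{homotopy} with $h^2cw_{yy}$ and integrate by parts in $y$. There are no boundary terms, and
\begin{align*}
\iint\frac{h^2c^2}yw_yw_{yy}&=\frac12\iint\Bigl(\frac{h^2c^2}{y^2}-\frac{\partial_y(h^2c^2)}y\Bigr)w_y^2\ge-C\delta m_1(m_2+m_1),\\
-\iint(B_\varsigma w)h^2cw_{yy}&=\iint(B_\varsigma w_y)h^2cw_y+\iint(B_\varsigma w)\partial_y(h^2c)w_y\\
&\ge(\kappa_0-C\delta)m_1^2-C\delta m_0m_1 .
\end{align*}
Thus $m_2^2+m_1^2\lsm\|g\|_Y^2+\delta m_0^2$. With \eqref{m0} we conclude that $m_0+m_1+m_2\lsm\|g\|_Y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_lin}]
Given $g$, let $w_i=\cR_ig$ and
\begin{align*}
\cR_0g=(1-\Pi)w_1+\Pi w_2 .
\end{align*}
By \eqref{hardy}, $\lambda\gtrsim1$, $\mu\lsm1$ and Lemma \ref{lem_ell},
\begin{align*}
\sup_y|\rho\mu w_2|_2\lsm\|f\mu w_2\|+\|f\sqrt c\,\partial_yw_2\|\lsm\|g\|_Y.
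\end{align*}
The kernel bounds for $\Pi$ now give $\|\cR_0g\|_X\lsm\|g\|_Y$. At $y=0$ we have $\cR_0g=\Pi w_2$, so they also give the second bound in \eqref{lin} for $\cR_0g$.

Let $K=c\Pi c^{-1}-\Pi$. Since $\Pi$ commutes with $\Delta_y$, we have $c\Delta_y\Pi=(\Pi+K)c\Delta_y$. Using $H(1-\Pi)=(1-\Pi)H_+$ and $H\Pi=-\Pi B$, we find
\begin{align*}
(c\Delta_y+H)\cR_0g=g+\mathcal Eg,\qquad \mathcal Eg=K(Bw_2+H_+w_1).
\end{align*}
The kernel of $K$ is $\Pi(\theta,\theta')\bigl(c(\theta,y)/c(\theta',y)-1\bigr)$. By \eqref{w2} and \eqref{ratio}, the kernel of $f\mu^{-1}Kf^{-1}$ and its $\theta'$-derivative are $O(\delta\exp(-\kappa_1|\theta-\theta'|/2))$. So this operator maps $H^{-1}(\R)$ to $L^2(\R)$ with norm $O(\delta)$. By Lemmas \ref{lem_hyp} and \ref{lem_ell},
\begin{align*}
\|\mathcal Eg\|_Y\lsm\delta\bigl(\|fw_2\|+\|fH_+w_1\|_{L_y^2H_\theta^{-1}}\bigr)\lsm\delta\|g\|_Y .
\end{align*}
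For small $\delta$ we can take $\cR=\cR_0(1+\mathcal E)^{-1}$.
\end{proof}

\section{Contraction estimates and existence of the blow-up solution}\label{sec_con}

We first solve \eqref{trunc} and let $n\to\infty$.

\begin{prop}\label{prop_exist}
For suitable $\delta$ and $R$ there is a real continuous function $w$ on $D_\infty=\bigcup_nD_n$ which solves \eqref{rem} in the interior in the sense of distributions. The function $w$, and all derivatives of $w(\cdot,0)$, are $O(\theta^{-j})$ for every $j$.
\end{prop}

\begin{proof}
Assume $\delta\le\gamma/8$. For large $R$ we have $\theta^{-\gamma-1}\le y^\sharp\le\theta^{-\gamma/2}$ on $D_n$, so that
\begin{align}\label{rho}
\theta^4\exp\Psi\Bigl(\frac\gamma2\log\theta\Bigr)\le\rho\le\theta^{(\gamma+1)/\delta}\exp\Psi\bigl((\gamma+1)\log\theta\bigr).
\end{align}
By \eqref{ab} and \eqref{w1}, on $D_n$ we have $|a_0|+|a_1|\lsm\delta^2\mu^2$ and $|a_2|\lsm\delta\mu\sqrt c$. Therefore
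\begin{align*}
\|\mathbf 1_{D_n}(a_0w+a_1w_\theta+a_2w_y)\|_Y\lsm\delta\|w\|_X .
\end{align*}
If $\|w\|_X\le1$, the Sobolev inequality in $\theta$ gives, on $D_n$,
\begin{align}\label{point}
|w|\lsm(\rho\mu)^{-1}\lsm\theta\rho^{-1}\le\theta^{-3}\lsm\delta\mu^2 .
\end{align}
Hence $\|\mathbf 1_{D_n}(N(w)-N(\tilde w))\|_Y\lsm\delta\|w-\tilde w\|_X$ on the unit ball of $X$. By \eqref{Psi} and \eqref{rho}, we have $\|\mathbf 1_{D_n}e\|_Y\le\delta$ for all $n$ once $R$ is large.

We now fix $\delta$ small and then $R$ large. For every $n$ the map
\begin{align*}
w\mapsto\cR\bigl[\mathbf 1_{D_n}(a_0w+a_1w_\theta+a_2w_y+N(w)+e)\bigr]
\end{align*}
is a contraction of the unit ball of $X$. Its fixed point $w_n$ is real and solves \eqref{rem} in $D_n$. Since $\Psi'\to\infty$, the bounds \eqref{rho}, \eqref{point} and \eqref{lin} show that $w_n$ and the derivatives of $w_n(\cdot,0)$ are $O(\theta^{-j})$ on $D_n$ for every $j$, uniformly in $n$.

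On a compact subset of $D_\infty$ the weights do not depend on $n$ for large $n$. There $w_n$ is bounded in $L_y^\infty H_\theta^1$ and $\partial_yw_n$ is bounded in $L^2$, so the sequence is equicontinuous. A subsequence converges locally uniformly, and its limit has the stated properties.
\end{proof}

We return to the variables $(t,x)$. By Lemma \ref{lem_coord} there is $T>0$ such that $z=Aw$ is defined and continuous on $\{0<\tau\le4T,\ r\le\tau\}$. It is $O(\tau^N)$ for every $N$, and $z(t,0)$ is flat. For $r>0$ it solves
\begin{align}\label{z}
z_{rr}+\frac krz_r-z_{tt}=g,\qquad g=(u^a+z)^p+\Box u^a .
\end{align}
By Theorem \ref{thm_app}, $g$ is a polynomial in $z$ with tempered coefficients and flat constant term.

\begin{lem}\label{lem_reg}
The function $z$ is smooth and flat in $\{|x|<\tau\le T\}$, and $u^a+z$ solves \eqref{nlw} there.
\end{lem}

\begin{proof}
For $0\le r\le T$ let $I_r=\{t:\ r<\tau<4T-r\}$, an interval of length at least $2T$. Call $h$ \emph{negligible} if $\sup_r\|\tau^{-N}h\|_{L^2(I_r)}<\infty$ for every $N$. We show by induction that every $\partial_t^jz$ is negligible. This is known for $j=0$.

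Assume it for all orders up to $j$. By the Sobolev inequality on $I_r$, the time derivatives of order less than $j$ are pointwise $O(\tau^N)$ for every $N$, as is $z$ itself. By the Leibniz rule $\partial_t^jg$ is negligible.

Let $h$ and $\tilde g$ be the mollifications in $t$, at scale $\epsilon$, of $\partial_t^jz$ and $\partial_t^jg$. Shorten each $I_r$ by $2\epsilon$ at both ends. Then $(r^kh_r)_r=r^k(h_{tt}+\tilde g)$, and $h$, $h_{tt}$, $\tilde g$ are continuous up to $r=0$. Since $h$ is bounded, the singular solution $r^{1-k}$ is absent. Thus
\begin{align}\label{radial}
h_r=r\int_0^1(h_{tt}+\tilde g)(t,\varsigma r)\,\varsigma^kd\varsigma ,
\end{align}
and $h$ is $C^2$. Multiply the equation for $h$ by $(r-t)^{-2N}h_r$ and integrate over $I_r$. The ends of $I_r$ move inward at unit speed, the term $kh_r^2/r$ is nonnegative, and the derivatives of the weight contribute a nonpositive multiple of $(h_t+h_r)^2$. Hence
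\begin{align*}
\frac d{dr}\int_{I_r}(r-t)^{-2N}(h_t^2+h_r^2)\,dt\le2\int_{I_r}(r-t)^{-2N}h_r\tilde g\,dt .
\end{align*}
Here $\tau\le r-t\le2\tau$. At $r=0$ the energy is bounded uniformly in $\epsilon$, because $h_r=0$ there and $z(t,0)$ is flat. Integrating in $r$ and letting $\epsilon\to0$, we find that $\partial_t^{j+1}z$ is negligible.

It follows that every $\partial_t^jz$ is $O(\tau^N)$ pointwise, and it is continuous by interpolation. Letting $\epsilon\to0$ in \eqref{radial} with $j=0$ gives
\begin{align*}
\nabla z(t,x)=x\int_0^1(z_{tt}+g)(t,\varsigma x)\,\varsigma^kd\varsigma .
\end{align*}
By induction on the number of space derivatives, $z$ is smooth and flat. Then \eqref{z} extends to the axis by continuity, and it says that $u^a+z$ solves \eqref{nlw}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Lemma \ref{lem_reg}, the Cauchy data of $u^a+z$ at $t=-T$ are radial and have bounded derivatives of all orders on $|x|<T$. Extend them to real radial functions $u_0,u_1\in C_c^\infty(\R^d)$, and let $u$ be the maximal smooth solution with these data. By local uniqueness, $u=u^a+z$ in $|x|<|t|$ for as long as $u$ exists and $t<0$.

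Conservation of energy and the radial Sobolev inequality give $|u|\le C|x|^{-(d-2)/2}$. Combining this with the formula inside the cone, we see that $u$ stays bounded for $t\le-\epsilon$, for each $\epsilon>0$. A bounded solution of \eqref{nlw} keeps all its Sobolev norms finite. So $u$ exists and is smooth on $[-T,0)$. The asymptotic formula follows from \eqref{phi}, \eqref{psia} and the flatness of $z$. On the axis $s=|t|^{1-\beta}$ and $\omega=(\beta-1)|t|^{-\beta}$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
By Theorem \ref{thm_profile} there is $d'\in\{4,5\}$ with $d'\le d$ such that $(d',p)$ admits a profile. Let $u$ be the solution given by Theorem \ref{thm_main} in dimension $d'$. If $d=d'$ we are done.

Otherwise write $x=(x',x'')\in\R^{d'}\times\R^{d-d'}$, and multiply the data of $u$ by a function in $C_c^\infty(\R^{d-d'})$ that equals $1$ for $|x''|\le T$. A global smooth solution with these data would agree with $u(t,x')$ in the cone $|x|<-t\le T$. This is impossible, because $u(t,0)$ is unbounded as $t\uparrow0$.
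\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} J. Bourgain, Problems in Hamiltonian PDE's, \emph{Geom. Funct. Anal.}, Special Volume (2000), 32--56.

\bibitem{BC} T. Buckmaster and J. Chen, Blowup for the defocusing septic complex-valued nonlinear wave equation in $\R^{4+1}$, arXiv:2410.15619.

\bibitem{E} M. S. P. Eastham, \emph{The Spectral Theory of Periodic Differential Equations}, Scottish Academic Press, 1973.

\bibitem{GKLS} P. B. Greene, L. Kofman, A. Linde and A. A. Starobinsky, Structure of resonance in preheating after inflation, \emph{Phys. Rev. D} 56 (1997), 6175--6192.

\bibitem{Gr} M. Grillakis, Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity, \emph{Ann. of Math.} 132 (1990), 485--509.

\bibitem{GS} M. D. Groves and G. Schneider, Modulating pulse solutions for a class of nonlinear wave equations, \emph{Comm. Math. Phys.} 219 (2001), 489--522.

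\bibitem{JLZ} J. Jang, D. Li and X. Zhang, Smooth global solutions for the two-dimensional Euler Poisson system, \emph{Forum Math.} 26 (2014), 645--701.

\bibitem{J} K. J\"orgens, Das Anfangswertproblem im Grossen f\"ur eine Klasse nichtlinearer Wellengleichungen, \emph{Math. Z.} 77 (1961), 295--308.

\bibitem{KM} C. E. Kenig and F. Merle, Nondispersive radial solutions to energy supercritical non-linear wave equations, with applications, \emph{Amer. J. Math.} 133 (2011), 1029--1065.

\bibitem{KV} R. Killip and M. Visan, The radial defocusing energy-supercritical nonlinear wave equation in all space dimensions, \emph{Proc. Amer. Math. Soc.} 139 (2011), 1805--1817.

\bibitem{K} K. Kirchg\"assner, Wave-solutions of reversible systems and applications, \emph{J. Differential Equations} 45 (1982), 113--127.

\bibitem{L} J. C. Luke, A perturbation method for nonlinear dispersive wave problems, \emph{Proc. Roy. Soc. London Ser. A} 292 (1966), 403--412.

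\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations, \emph{Invent. Math.} 227 (2022), 247--413.

\bibitem{SWZ1} F. Shao, D. Wei and Z. Zhang, Self-similar imploding solutions of the relativistic Euler equations, arXiv:2403.11471.

\bibitem{SWZ2} F. Shao, D. Wei and Z. Zhang, On blow-up for the supercritical defocusing nonlinear wave equation, \emph{Forum Math. Pi} 13 (2025).

\bibitem{SS} J. Shatah and M. Struwe, Regularity results for nonlinear wave equations, \emph{Ann. of Math.} 138 (1993), 503--518.

\bibitem{St} M. Struwe, Globally regular solutions to the $u^5$ Klein--Gordon equation, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 15 (1988), 495--513.

\bibitem{Tao} T. Tao, Finite-time blowup for a supercritical defocusing nonlinear wave system, \emph{Anal. PDE} 9 (2016), 1999--2030.

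\bibitem{W} G. B. Whitham, Non-linear dispersive waves, \emph{Proc. Roy. Soc. London Ser. A} 283 (1965), 238--261.

\end{thebibliography}

\end{document}
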